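# Large deviations for a hard-sphere gas beyond Lanford's time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodineau, Gallagher, Saint-Raymond and Simonella computed the large deviation rate for the empirical measure of a dilute hard-sphere gas, for times below Lanford's time. We prove matching upper and lower bounds, with the same rate, on an arbitrarily long interval $[0,T]$. They hold for paths whose initial datum and control are within $ce^{-CT}$ of equilibrium, in every dimension $d\ge2$. In the same regime we prove exponential concentration around the Boltzmann solution, and Gaussian bounds on the correlation functions of all orders.

## 1. The result

### Setting

Let $d\ge2$, $\mathbb D=\mathbb T^d\times\mathbb R^d$, $0<\varepsilon<1/4$ and $\mu=\varepsilon^{1-d}$. Let $\mathbb P_f$ be the law of the deterministic dynamics of hard spheres of diameter $\varepsilon$, with initial density proportional to
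$$\frac{\mu^N}{N!}\prod_{i}f(x_i,v_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon},\qquad N\ge0 .$$
The empirical measure is $\pi_t=\mu^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$. On paths we use $\mathbf d(\pi,\varphi)=\sup_{t\le T}d_{BL}(\pi_t,\varphi_t)$, where $d_{BL}$ is the bounded Lipschitz distance. At a continuous path, $\mathbf d$ defines the same neighbourhoods as the Skorokhod distance.

Put $B=((v-v_*)\cdot\omega)_+$, let $v',v_*'$ be the scattered velocities, and set
$$\Delta p=p(t,x,v')+p(t,x,v_*')-p(t,x,v)-p(t,x,v_*).$$
The Boltzmann equation with control $p$ is
$$(\partial_t+v\cdot\nabla_x)\varphi=\int B\,\big(\varphi'\varphi_*'e^{-\Delta p}-\varphi\varphi_*e^{\Delta p}\big)\,dv_*d\omega .\tag{1}$$
A *solution* is a nonnegative distributional solution, weakly continuous in time and bounded by a Gaussian in $v$. We write $\|p\|=\max(\sup|p|,\operatorname{Lip}p)$.

The rate function of Rezakhanlou [9] (see also Bouchet [10]) is
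$$\widehat{\mathcal F}(T,\varphi)=\int\Big(\varphi_0\log\frac{\varphi_0}{f^0}-\varphi_0+f^0\Big)+\sup_{q\text{ bounded}}\int_0^T\Big\{\int q\,(\partial_t+v\cdot\nabla_x)\varphi-\mathcal H(\varphi_t,q_t)\Big\}dt,$$
where $\mathcal H(\varphi,q)=\frac12\int B\varphi\varphi_*(e^{\Delta q}-1)\,dx\,dv\,dv_*d\omega$. If $\varphi$ solves (1), the expression under the supremum equals
$$\frac12\int_0^T\!\!\int B\varphi\varphi_*\big(e^{\Delta p}\Delta q-e^{\Delta q}+1\big).\tag{2}$$
This is maximal at $q=p$. We call the maximum $I(\varphi)$.

### Previous results

* **Large deviations.** Theorem 3 of [1] identifies $\widehat{\mathcal F}$ as the rate at solutions of (1) with $\varphi_0=f^0e^{p(0)}$ and $\|p\|\le r$. The datum $f^0$ and its spatial gradient have Gaussian bounds. The time of validity stays below Lanford's time, even at equilibrium and as $r\to0$.
* **Law of large numbers.** Deng, Hani and Ma [4, 5] derive the Boltzmann equation on its whole regular lifespan, in $\mathbb R^d$, $\mathbb T^2$ and $\mathbb T^3$. They obtain an $L^1$ error that is a power of $\varepsilon$, for correlation functions of order at most $|\log\varepsilon|$. The preprint [6] treats tori of dimension $d\ge4$.
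* **Gaussian fluctuations.** These are known for all times at equilibrium [2]. The preprint [7] obtains the finite-dimensional laws in $\mathbb R^3$ on the regular lifespan.
* **The limiting equations.** Qi [8] solves the associated Hamilton–Jacobi equation globally near a Maxwellian. He notes that its link with the particle system beyond short times remains to be proved.

To my knowledge, the short-time theorem of [1] is still the best result on dynamical large deviations for this model.

### New result

Fix any $\rho>0$, and put
$$M(v)=\rho(2\pi)^{-d/2}e^{-|v|^2/2},\qquad w=\langle v\rangle^2=1+|v|^2,\qquad \bar M=Me^{w/8}.$$

**Theorem 1.** There are $c,C>0$, depending only on $d$ and $\rho$, with the following property. Let $T>0$ be arbitrary and let $r=ce^{-CT}$. Let $\varphi^0=Me^g$ with $g$ measurable and $|g|\le rw$, and let $\|p\|\le r$. Then (1) has a unique solution $\varphi$ on $[0,T]$ with datum $\varphi^0$, and the following hold.

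**(a)** For every $f^0$ such that $\log(f^0/\varphi^0)$ is bounded and continuous,
$$\lim_{\alpha\to0}\liminf_{\varepsilon\to0}\frac1\mu\log\mathbb P_{f^0}\big(\mathbf d(\pi,\varphi)\le\alpha\big)=\lim_{\alpha\to0}\limsup_{\varepsilon\to0}\frac1\mu\log\mathbb P_{f^0}\big(\mathbf d(\pi,\varphi)\le\alpha\big)=-\widehat{\mathcal F}(T,\varphi).$$

**(b)** If $p=0$, then for every $\alpha>0$,
$$\limsup_{\varepsilon\to0}\frac1\mu\log\mathbb P_{\varphi^0}\big(\mathbf d(\pi,\varphi)>\alpha\big)<0 .$$

**(c)** Under $\mathbb P_{\varphi^0}$, the rescaled correlation functions satisfy $F^\varepsilon_m(t)\le\bar M^{\otimes m}$ almost everywhere, for all $\varepsilon$, all $m\ge1$ and all $t\le T$.

Thus near equilibrium the large deviation theorem of [1] holds up to a time of order $\log(1/r)$, which is unbounded. Parts (b) and (c) give exponential concentration and pointwise bounds at all orders, in place of the polynomial $L^1$ estimates of [4, 5].

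The smallness condition is a real restriction. I do not treat large controls over long times, or general regular solutions far from equilibrium.

**Example.** Let $g=g(v)$ with $\|g\|\le r$. The constant path $\varphi=Me^g$ solves (1) with $p=g/2$. The cost for an equilibrium gas to remain in this state during $[0,T]$ is therefore exactly
$$\int\Big(\varphi\log\frac\varphi M-\varphi+M\Big)+\frac T4\int B\Big(\sqrt{\varphi'\varphi_*'}-\sqrt{\varphi\varphi_*}\Big)^2 .$$

### Method

The main new step is Proposition 4. It bounds exponential moments of the change in a path functional caused by inserting particles. Crossing one short time window worsens the constant in this bound. Jensen's inequality restores the constant at the price of a smaller exponent, so the length of the windows never has to shrink.

Several tools are borrowed. The insertion identity (5) is the Georgii–Nguyen–Zessin formula [11]. Lemma 2 adapts the rigid translation argument of [1, §8.1] and [3] to two coupled systems. Lemma 6 is a velocity averaging lemma [12]. Section 6 follows the exponential martingale scheme used for stochastic systems in [13, 9]. The only result on hard spheres used without proof is Alexander's theorem [14], recalled below.

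Constants $C$ depend only on $d$ and $\rho$, unless indicated by a subscript.

## 2. Clusters in one time window

For a finite configuration $X\subset\mathbb D$, write $w(X)=\sum_{z\in X}w(z)$ and $f^X=\prod_{z\in X}f(z)$. We call $w(X)$ the *weight* of $X$. The measure $\nu=\sum_m\frac{\mu^m}{m!}dz_1\cdots dz_m$ satisfies
$$\int\sum_{X\subset Z}F(X,Z\setminus X)\,\nu(dZ)=\iint F(X,Z)\,\nu(dX)\nu(dZ).\tag{3}$$

Call a configuration *good* if its particles are at distances greater than $\varepsilon$ and its flow exists for all times, with locally finitely many collisions, all binary and non-grazing. By [14], almost every non-overlapping configuration is good, and the flow preserves $\nu$. It also preserves $w(X)$ and $M^X$, so $\mathbb P_M$ is stationary.

Each argument in Sections 2–5 uses finitely many time steps. Call $Z$ *regular* if every configuration obtained from it by repeatedly taking subsets and flowing forward or backward by these steps is good. Almost every non-overlapping configuration is regular. Regularity is preserved by these operations, by translations and by Galilean boosts. Let $\chi$ be its indicator.

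Fix a time window of length $\tau$, run either forward or backward, and let $Z\cup Y$ be regular. Join two particles if they collide during the window in the system $Z$ **or** in the system $Z\cup Y$. The *cluster of $Y$ in $Z$* is the set $X$ of particles of $Z$ connected to $Y$.

In both systems, $Z\setminus X$ has no collision with the remaining particles. Hence it evolves autonomously, and so do $X$ in the first system and $X\cup Y$ in the second. Let $\mathcal C(X;Y)$ be the indicator that $X\cup Y$ is regular and that the cluster of $Y$ in $X$ is all of $X$. Every cluster satisfies $\mathcal C(X;Y)=1$.

**Lemma 2.** There is $C_0$ such that, for all $Y\ne\emptyset$ and $m\ge0$,
$$\int_{|X|=m}M^Xe^{w(X)/4}\,\mathcal C(X;Y)\,\nu(dX)\le(C_0\tau)^me^{w(Y)/8}.$$

*Proof.* Let $m\ge1$, label $X$ by $1,\dots,m$, and fix its velocities. Treat $Y$ as a single vertex $0$. Put $w_0=w(Y)$ and $w_i=w(v_i)$.

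Read the collisions of both systems chronologically, breaking ties arbitrarily. Starting from the partition of $\{0,\dots,m\}$ into singletons, exactly $m$ collisions merge two blocks. Let the $j$th merge $P_j$ and $P_j'$ at time $s_j$, where $\min P_j<\min P_j'$.

Fix this sequence of blocks, and set $\xi_j=x_{\min P_j'}-x_{\min P_j}$, with $x_0=0$. This triangular change of variables preserves Lebesgue measure on $(\mathbb T^d)^m$.

Until time $s_j$, the two blocks evolve autonomously in each system. Their autonomous trajectories are determined by $\xi_1,\dots,\xi_{j-1}$ up to translation, and $\xi_j$ is their relative translation. The time $s_j$ is the first contact between these trajectories in either system.

A ball of radius $\varepsilon$ moving at speed $V$ sweeps new volume at rate at most $C\varepsilon^{d-1}V$. Also $|v-v_*|\le w(v)w(v_*)$, and each block conserves its weight. So, given $\xi_1,\dots,\xi_{j-1}$, the set of $\xi_j$ with first contact in $(a,b]$ has measure at most
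$$C\mu^{-1}(b-a)\,w(P_j)w(P_j').$$
Integrating in the order $\xi_m,\dots,\xi_1$, subject to $0<s_1\le\dots\le s_m\le\tau$, gives at most
$$\frac{(C\tau/\mu)^m}{m!}\prod_jw(P_j)w(P_j').$$

Summing the last product over sequences of blocks is the same as summing $\prod_iw_i^{\deg i}$ over trees on $\{0,\dots,m\}$ with ordered edges. By the Cayley–Prüfer formula the sum is $m!\,w_0\cdots w_mS^{m-1}$, where $S=\sum_iw_i$. Therefore
$$\frac{\mu^m}{m!}\int\mathcal C(X;Y)\,dx_1\cdots dx_m\le(C\tau)^mw_1\cdots w_m\frac{S^m}{m!}\le(8C\tau)^mw_1\cdots w_m\,e^{S/8}.$$
Finally integrate the velocities, using $\int wMe^{3w/8}dv<\infty$. ∎

Set $\tau_0=\min(1,1/(2C_0))$. Call the law of a random configuration $Z$ *dominated* if
$$\mathbb E\sum_{X\subset Z}F(X)\le\int F(X)\bar M^X\nu(dX)\qquad\text{for all }F\ge0.$$
This is the correlation bound in Theorem 1(c).

**Lemma 3.** Suppose the law of $Z=Z(t)$ is dominated. Let $J=[t,t+\sigma]$ with $\sigma\le\tau_0$.

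1. For $h\ge0$, we have $\mathbb Ee^{\mu\pi_t(h)}\le\exp\big(\mu\int\bar M(e^h-1)\big)$.
2. The total weight $W_J$ of the particles that collide during $J$ satisfies $\mathbb Ee^{W_J/8}\le e^{C\mu\sigma}$. In particular $\mathbb EW_J\le C\mu\sigma$.
3. The components of the collision graph on $J$ with at least three particles have expected total weight at most $C\mu\sigma^2$.
4. For fixed $Y$, the probability that $Z\cup Y$ is regular and $Y$ collides with $Z$ during $J$ is at most $C\sigma e^{w(Y)/8}$.

*Proof.* For item 1, expand $\prod_{z\in Z}(1+(e^{h(z)}-1))$.

Call $X$ connected if its own collision graph on $J$ is connected. Lemma 2, with $Y$ one particle of $X$, gives
$$\int_{|X|=m+1,\ X\text{ connected}}\bar M^Xe^{w(X)/8}\,\nu(dX)\le C\mu(C_0\sigma)^m .$$
Summing over $m\ge2$ proves item 3.

For item 2, bound $e^{W_J/8}$ by the sum of $\prod_ie^{w(X_i)/8}$ over all families of disjoint connected sets $X_i\subset Z$ of size at least two. By domination and (3), the expectation is at most $\exp\big(C\mu\sum_{m\ge1}(C_0\sigma)^m\big)$.

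In item 4 the cluster of $Y$ is nonempty, so we sum Lemma 2 over $m\ge1$. ∎

## 3. The insertion estimate

Fix $0=t_0\le\dots\le t_n$ with $t_k-t_{k-1}\le\tau_0$. Let $U=U_1+\dots+U_n$, where $U_k$ is a real measurable function of the trajectories during $[t_{k-1},t_k]$ and $U_k(\emptyset)=0$. Assume that
$$|U_k(Z\cup X)-U_k(Z)|\le\kappa\,w(X)\tag{4}$$
whenever $Z$ and $X$ do not collide with each other during that window.

Let $\mathbb Q$ be the probability measure proportional to $e^U\mathbb P_M$, and let $\mathbb E_k$ be the expectation over $Z=Z(t_k)$ under $\mathbb Q$. Regard $U_k^-=\sum_{j\le k}U_j$ and $U_k^+=\sum_{j>k}U_j$ as functions of $Z(t_k)$. Put
$$D_k^\pm(Y|Z)=U_k^\pm(Z\cup Y)-U_k^\pm(Z).$$
Stationarity of $\mathbb P_M$ and (3) give
$$\mathbb E_k\sum_{X\subset Z}F(X,Z\setminus X)=\int\nu(dX)\,M^X\,\mathbb E_k\Big[\chi(Z\cup X)\,e^{(D_k^-+D_k^+)(X|Z)}F(X,Z)\Big].\tag{5}$$

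**Proposition 4.** If $\kappa\le256^{-n}/8$, then for every $\varepsilon$, $k$ and $Y$,
$$\mathbb E_k\Big[\chi(Z\cup Y)\,e^{4|D_k^-(Y|Z)|+4|D_k^+(Y|Z)|}\Big]\le e^{w(Y)/8}.\tag{6}$$
In particular, by (5), the law of $Z(t_k)$ under $\mathbb Q$ is dominated.

*Proof.* For $\theta\in[0,1]$ let $\mathbb Q^\theta\propto e^{\theta U}\mathbb P_M$. Formula (5) holds for $\mathbb Q^\theta$ with a factor $\theta$ in the exponent. Let $\|D_k^\pm\|_\theta$ be the infimum of the $b>0$ such that
$$\mathbb E^\theta_k\big[\chi(Z\cup Y)\,e^{|D_k^\pm(Y|Z)|/b}\big]\le e^{w(Y)/8}\qquad\text{for all }Y\neq\emptyset .$$
Put $N(\theta)=\max_{k,\pm}\|D_k^\pm\|_\theta$ and $b_0=256^n\kappa\le1/8$.

**Step 1: if $\theta=0$ or $N(\theta)\le1/4$, then $N(\theta)\le b_0$.**

Let $\Phi$ be the backward flow from $t_k$ to $t_{k-1}$, and let $X$ be the cluster of $Y$ in $Z$ for this window. Put
$$X_0=\Phi X,\qquad X_1=\Phi(X\cup Y),\qquad Z_0=\Phi(Z\setminus X).$$
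At time $t_{k-1}$ the two systems are $Z_0\cup X_0$ and $Z_0\cup X_1$. Hence (4) gives
$$|D_k^-(Y|Z)|\le2\kappa\,w(X\cup Y)+|D_{k-1}^-(X_0|Z_0)|+|D_{k-1}^-(X_1|Z_0)| .$$

Take $b=\max(16\kappa,\,4\|D_{k-1}^-\|_\theta)$. Sum over all candidates for $X_0\subset Z(t_{k-1})$, apply (5) at time $t_{k-1}$, and change variables from $X_0$ to $X$. This yields
$$\mathbb E_k^\theta\big[\chi(Z\cup Y)e^{|D_k^-(Y|Z)|/b}\big]\le\int\nu(dX)\,M^X\mathcal C(X;Y)\,e^{w(X\cup Y)/8}\,\Lambda(X),$$
where, writing $D^\pm=D^\pm_{k-1}(\cdot|Z)$,
$$\Lambda(X)=\mathbb E^\theta_{k-1}\Big[\chi(Z\cup X_0)\chi(Z\cup X_1)\,e^{\theta D^-(X_0)}\,e^{\theta D^+(X_0)}\,e^{|D^-(X_0)|/b}\,e^{|D^-(X_1)|/b}\Big].$$

Apply Hölder's inequality with four exponents equal to $4$. The hypothesis of Step 1 controls the first two exponentials, and the choice of $b$ controls the last two. Thus $\Lambda(X)\le e^{w(X\cup Y)/8}$. By Lemma 2 and $w(Y)\ge1$,
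$$\mathbb E_k^\theta\big[\chi(Z\cup Y)e^{|D_k^-(Y|Z)|/b}\big]\le2e^{3w(Y)/8}\le e^{2w(Y)} .$$

Jensen's inequality with the power $1/16$ now gives $\|D_k^-\|_\theta\le16b$. Since $D_0^-=0$, induction gives $\|D_k^-\|_\theta\le256^k\kappa$. The same argument with the forward flow, starting from $D_n^+=0$, bounds $D_k^+$.

**Step 2: continuation in $\theta$, at fixed $\varepsilon$.**

By (4), $|U|\le n\kappa\,w(Z)\le w(Z)/8$. So $\Xi(\theta)=\mathbb E_Me^{\theta U}$ is finite, positive and continuous on $[0,2]$. There is therefore $\eta>0$ such that, for $\theta,\theta'\in[0,1]$ with $0\le\theta'-\theta\le\eta$,
$$\Big\|\frac{d\mathbb Q^{\theta'}}{d\mathbb Q^\theta}\Big\|_{L^2(\mathbb Q^\theta)}^2=\frac{\Xi(2\theta'-\theta)\,\Xi(\theta)}{\Xi(\theta')^2}\le e^{1/8}.$$
Cauchy–Schwarz and $w(Y)\ge1$ then give $N(\theta')\le2N(\theta)$.

So $N(\theta)\le b_0$ implies $N(\theta')\le1/4$, and Step 1 improves this to $N(\theta')\le b_0$. Starting at $\theta=0$, finitely many steps give $N(1)\le1/8$. One more application of Cauchy–Schwarz gives (6). ∎

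## 4. Additivity and averaging

Keep the assumptions of Proposition 4, with the times $t_k$ independent of $\varepsilon$. Assume also that there is $L$, independent of $\varepsilon$, such that
$$|U_k(Z\cup X\cup\tilde X)-U_k(Z\cup X)-U_k(Z\cup\tilde X)+U_k(Z)|\le L\,w(X)w(\tilde X)/\mu\tag{7}$$
whenever $Z$, $X$ and $\tilde X$ do not collide with one another during the $k$th window. Define
$$\Gamma_k(Y,\tilde Y|Z)=D_k^-(Y\cup\tilde Y|Z)-D_k^-(Y|Z)-D_k^-(\tilde Y|Z),$$
$$\gamma_k(Y,\tilde Y)=\mathbb E_k\big[\chi(Z\cup Y\cup\tilde Y)\min(1,|\Gamma_k(Y,\tilde Y|Z)|)\big].$$
Let $G_{u,s}(x,v)=(x-su,v+u)$. This boost leaves positions unchanged a time $s$ in the future.

**Lemma 5.** For every $k$, $s>0$ and $R<\infty$,
$$\lim_{\varepsilon\to0}\ \sup_{w(Y),\,w(\tilde Y)\le R}\ \int_{|u|\le R}\gamma_k(Y,G_{u,s}\tilde Y)\,du=0 .$$

*Proof.* We use induction on $k$. Note that $\Gamma_k=0$ if $k=0$ or if one of the two sets is empty. Let $\Phi$ be the backward flow over the $k$th window, of length $\tau$.

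Run the four systems $Z$, $Z\cup Y$, $Z\cup\tilde Y$ and $Z\cup Y\cup\tilde Y$ backward. Treat $Y$ and $\tilde Y$ as two vertices, and add the collisions of all four systems as edges, in the order they occur. Stop just before the first edge that would connect $Y$ to $\tilde Y$, or else at the end of the window.

Let $X,\tilde X\subset Z$ be the sets then connected to $Y$ and $\tilde Y$. Put $Y_0=X$ and $Y_1=X\cup Y$, and define $\tilde Y_0,\tilde Y_1$ likewise. These sets evolve autonomously until the stopping time, so $\mathcal C(X;Y)=\mathcal C(\tilde X;\tilde Y)=1$.

If we stopped early, then for some $a,b\in\{0,1\}$ the autonomous trajectories of $Y_a$ and $\tilde Y_b$ come within distance $\varepsilon$. We write this as $Y_a\sim\tilde Y_b$.

Otherwise put $Z_0=Z\setminus(X\cup\tilde X)$. Then
$$\Gamma_k(Y,\tilde Y|Z)=\sum_{a,b}(-1)^{a+b}\,\Gamma_k(Y_a,\tilde Y_b|Z_0).$$
By (7), each $\Gamma_k(Y_a,\tilde Y_b|Z_0)$ differs from $\Gamma_{k-1}(\Phi Y_a,\Phi\tilde Y_b|\Phi Z_0)$ by at most $Lw(Y_a)w(\tilde Y_b)/\mu$.

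Now sum over the candidates $X,\tilde X$. For the terms containing $\Gamma_{k-1}$, use (5) at $t_{k-1}$, Cauchy–Schwarz and (6). For the other terms, use domination. With $m_Y(dX)=\bar M^X\mathcal C(X;Y)\nu(dX)$, we obtain
$$\gamma_k(Y,\tilde Y)\le\iint m_Y(dX)\,m_{\tilde Y}(d\tilde X)\sum_{a,b}\Big\{\mathbf 1_{Y_a\sim\tilde Y_b}+\min\Big(1,\frac{Lw(Y_a)w(\tilde Y_b)}\mu\Big)+\gamma_{k-1}(\Phi Y_a,\Phi\tilde Y_b)^{1/2}\Big\}.$$

Apply this with $G_{u,s}\tilde Y$ in place of $\tilde Y$. Lemma 2 gives $\int e^{w(X)/8}m_Y(dX)\le2e^{w(Y)/8}$. So clusters of weight greater than $R'$ contribute at most $C_Re^{-R'/8}$.

In the remaining integral, substitute $G_{u,s}\tilde X$ for $\tilde X$. The boost preserves $\nu$ and $\mathcal C$, and changes $\bar M^{\tilde X}$ by a factor at most $C_{R,R'}$. We can then integrate in $u$ first, with $Y_a$ and $\tilde Y_b$ fixed and of bounded weight. Each of the three terms tends to zero uniformly:

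* **First term.** At backward time $s'\in[0,\tau]$, the boost shifts the trajectories of $\tilde Y_b$ by $-(s+s')u$. Speeds and particle numbers are bounded. A contact therefore forces a distance $O(\varepsilon)$ at one of $O(1/\varepsilon)$ grid times. Since $s+s'\ge s>0$, each grid time restricts $u$ to a set of measure $O(\varepsilon^d)$. The total is $O(\varepsilon^{d-1})$.
* **Second term.** This is $O(1/\mu)$.
* **Third term.** We have $\Phi G_{u,s}=G_{u,s+\tau}\Phi$, so the induction hypothesis and Cauchy–Schwarz apply.

Let $\varepsilon\to0$ and then $R'\to\infty$. ∎

Let $\mathsf H=L^2(\mathbb D,M^{-1}dx\,dv)$, and let $S_sF(x,v)=F(x-sv,v)$ denote free transport.

**Lemma 6.** Let $b(s,x,v,v_*)$ be continuous and bounded by a multiple of $\langle v\rangle\langle v_*\rangle$. Then
$$\mathcal B(F,G)=\int_0^\sigma\!\!\int b\;S_sF(x,v)\,S_sG(x,v_*)\,dx\,dv\,dv_*\,ds$$
is the bilinear form of a compact operator on $\mathsf H$. In particular it is sequentially weakly continuous. Moreover, translating $F$ and $G$ in $x$ by $y$ and $y_*$ changes it by $o(1)\|F\|_{\mathsf H}\|G\|_{\mathsf H}$ as $y,y_*\to0$.

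*Proof.* The norm of $\mathcal B$ is at most $\sigma\sup_{s,x}\|b(s,x,\cdot)\|_{L^2(MM_*)}$. By approximation we may take $b=a(s,x)\psi(v)\psi_*(v_*)$, with $a$ continuous and $\psi,\psi_*\in C_c^\infty$.

It then suffices to show that $A:F\mapsto\int\psi\,S_sF\,dv$ is compact from $L^2(\mathbb D)$ to $L^2([0,\sigma]\times\mathbb T^d)$. On the Fourier mode $\xi\in\mathbb Z^d$, the operator $AA^*$ has kernel $\widehat{\psi^2}((s-s')\xi)$. Its Hilbert–Schmidt norm is finite and tends to zero as $|\xi|\to\infty$, which proves compactness.

The last assertion follows because translations converge strongly to the identity. ∎

## 5. An approximate exponential martingale

Let $K_\delta\ge0$ be an even smooth mollifier on $\mathbb T^d$, supported in $|x|\le\delta$. For a positive measure $\pi$ on $\mathbb D$, put $\pi^x(dv)=\int K_\delta(x-y)\pi(dy,dv)$. Let $R_0=\int\langle v\rangle\bar M\,dv$, and fix a smooth compactly supported $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,R_0+2]$. Define
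$$\mathcal H^\delta(\pi,p)=\frac12\int dx\;\zeta\big(\pi^x(\langle v\rangle)\big)\int B\,(e^{\Delta p}-1)\,\pi^x(dv)\,\pi^x(dv_*)\,d\omega .$$

For $\|p\|\le1$, the kernel is bounded by $C\|p\|\langle v\rangle\langle v_*\rangle$. Because of the cutoff, the integrand has first and second derivatives in $\pi^x$ bounded by $C\|p\|$, for the norm weighted by $\langle v\rangle$. Hence, for positive measures $\pi,\alpha,\beta$,
$$|\mathcal H^\delta(\pi+\alpha,p)-\mathcal H^\delta(\pi,p)|\le C\|p\|\,\alpha(w),\tag{8}$$
with $C$ **independent of $\delta$**. The second difference in the directions $\alpha,\beta$ is at most $C_\delta\,\alpha(w)\beta(w)$. The same bounds hold for $\partial_\theta\mathcal H^\delta(\pi,\theta p)$, $0\le\theta\le1$.

For $p\in C^1$, set
$$\mathcal A^\delta_{[a,b]}(p)=\pi_b(p_b)-\pi_a(p_a)-\int_a^b\Big\{\pi_t\big((\partial_t+v\cdot\nabla_x)p\big)+\mathcal H^\delta(\pi_t,p_t)\Big\}dt .$$

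Fix $T$, let $n=\lceil T/\tau_0\rceil+2$, and let $r_1=c_1256^{-n}$ with $c_1$ small. Suppose $|g|\le r_1w$, $\|p\|\le r_1$ and $\theta_k\in[0,1]$. Consider
$$U=\mu\pi_0(g)+\mu\sum_k\mathcal A^\delta_{[t_{k-1},t_k]}(\theta_kp),\tag{9}$$
with the first term included in $U_1$. By (8), it satisfies (4) with $\kappa=Cr_1\le256^{-n}/8$. It also satisfies (7) with $L=C_\delta$. So Proposition 4 and Lemma 5 apply to every such $U$.

**Proposition 7.** If $|g|\le r_1w$, $p\in C^1$ and $\|p\|\le r_1$, then
$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\Big|\frac1\mu\log\mathbb E_{Me^g}\,e^{\mu\mathcal A^\delta_{[0,T]}(p)}\Big|=0 .$$

*Proof.* Cut $[0,T]$ into slices $J=[t,t+\sigma]$ of equal length $\sigma\le\tau_0$. For one slice and $\theta\in[0,1]$, take
$$U=\mu\pi_0(g)+\mu\mathcal A^\delta_{[0,t]}(p)+\mu\mathcal A^\delta_J(\theta p).$$
This has the form (9), with $n-1$ windows covering $[0,t]$ and last window $J$.

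Write $\mathbb E$ for the expectation under the corresponding $\mathbb Q$, and set $Z=Z(t)$ and $D^\pm=D^\pm_{n-1}$. Constants in $O(\cdot)$ are independent of $\varepsilon,\delta,\sigma,\theta,t$. The notation $o(1)$ refers to $\varepsilon\to0$ with the other parameters fixed.

Let $\Sigma(X)$ be the sum of the jumps of $p$ along the trajectories of the system $X$ during $J$. Telescoping along each trajectory gives $|\Sigma(X)|\le3r_1w(X)$, whatever the number of collisions. We have
$$\partial_\theta\frac1\mu\log\mathbb E_Me^U=E_1-E_2,$$
where
$$E_1=\frac1\mu\mathbb E\,\Sigma(Z),\qquad E_2=\int_0^\sigma\mathbb E\,\partial_\theta\mathcal H^\delta(\pi_{t+s},\theta p_{t+s})\,ds .$$
Both are uniformly bounded. We show that they nearly cancel.

**Step 1: isolated pairs.** Call a pair $X\subset Z$ *isolated* if it does not collide with $Z\setminus X$ during $J$. For a pair $X$, put
$$\lambda_2(X)=\mathbb E\big[\chi(Z\cup X)e^{D^-(X|Z)}\big]\le e^{w(X)/8}.$$

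If an inserted pair $X$ does not collide with $Z$ during $J$, then (8) gives
$$D^+(X|Z)=\theta\Sigma(X)+O(r_1\sigma w(X)).$$
The event that it does collide contributes at most $C\sigma^{1/2}e^{w(X)/8}$ to $\lambda_2(X)$, by item 4 of Lemma 3, (6) and Cauchy–Schwarz. By (5), isolated pairs therefore have intensity
$$M^X\Big\{e^{\theta\Sigma(X)}\lambda_2(X)+O\big(\sigma^{1/2}e^{w(X)/4}\big)\Big\}\,\nu(dX).\tag{10}$$

Let $b_\omega=B\,\Delta p\,e^{\theta\Delta p}$, evaluated at $(t+s,x,v,v_*,\omega)$. For $y,y_*\in\mathbb R^d$, put
$$z=(x+y-sv,\,v),\qquad z_*=(x+y_*-sv_*,\,v_*),$$
$$\mathcal R_\omega(y,y_*)=\int_0^\sigma\!\!\int b_\omega\,MM_*\,\lambda_2(\{z,z_*\})\,dx\,dv\,dv_*\,ds .$$

**Step 2: the collision term.** The quantity $\Sigma$ is additive over components of the collision graph and vanishes on singletons. By item 3 of Lemma 3, components with at least three particles contribute $O(\sigma^2)$ to $E_1$.

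Colliding pairs are parametrised by $(z,z_*)$ with $y=0$ and $y_*=\varepsilon\omega$. The Jacobian is given by
$$\mu\,dz\,dz_*=B\,ds\,d\omega\,dx\,dv\,dv_* .$$
When $\sigma|v-v_*|\le1/2$, the parametrisation is one-to-one, the pair collides exactly once, and $\Sigma=\Delta p+O(\varepsilon)$. The faster pairs are still covered by the parametrisation, and contribute $O(\sigma^2)$ by Gaussian decay. So (10) gives
$$E_1=\frac12\int\mathcal R_\omega(0,\varepsilon\omega)\,d\omega+O(\sigma^{3/2})+o(1).\tag{11}$$

**Step 3: the compensator.** In $E_2$, replace $\pi_{t+s}$ by the empirical measure of the particles that have no collision during $J$. By (8) and item 2 of Lemma 3, the error is $O(\sigma^2)$.

The argument of $\zeta$ is now at most $\pi_t(h)$, where $h(y,v)=K_\delta(x-y-sv)\langle v\rangle$ and $\int\bar Mh=R_0$. By item 1 of Lemma 3, there is $a=a(\delta)>0$ such that
$$\mathbb Q\big(\pi_t(h)>R_0+1+\ell\big)\le e^{-a\mu\ell}\qquad(\ell\ge0),$$
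uniformly in $x$ and $s$. Removing the cutoff $\zeta$ therefore costs $o(1)$.

Expand the resulting quadratic form. The diagonal terms vanish, since $B=0$ when $v=v_*$. What remains is a sum over isolated pairs without internal collision, for which $\Sigma=0$. Pairs with an internal collision have Gaussian-weighted Lebesgue measure $O(\varepsilon^{d-1})$, so including them in the integral costs $o(1)$. Thus (10) gives
$$E_2=\frac12\int\!\!\iint K_\delta(y)K_\delta(y_*)\,\mathcal R_\omega(y,y_*)\,dy\,dy_*\,d\omega+O(\sigma^{3/2})+o(1).\tag{12}$$

**Step 4: factorisation.** Let $\lambda(z)=\chi(Z\cup\{z\})e^{D^-(\{z\}|Z)}$. For almost every pair at distance greater than $\varepsilon$, almost surely
$$\chi(Z\cup\{z,z_*\})=\chi(Z\cup\{z\})\,\chi(Z\cup\{z_*\}).$$
For such pairs, the inequality $|e^a-e^b|\le(e^a+e^b)\min(1,|a-b|)$ and (6) give
$$\big|\lambda_2(\{z,z_*\})-\mathbb E\,\lambda(z)\lambda(z_*)\big|\le2e^{(w+w_*)/8}\,\gamma_{n-1}(\{z\},\{z_*\})^{1/2}.$$

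The exceptional null set is harmless, because the measures on $(z,z_*)$ in (11) and (12) are absolutely continuous. For fixed $s>0$, the $v_*$ that put the pair at distance at most $\varepsilon$ have vanishing Gaussian measure.

Finally, $z_*=G_{v_*,s}(x+y_*,0)$, so Lemma 5 applies with $u=v_*$. By dominated convergence, we may replace $\lambda_2$ by $\mathbb E\,\lambda(z)\lambda(z_*)$ in (11) and (12), at a cost $o(1)$.

**Step 5: averaging.** The random function $F=M\lambda$ satisfies $\mathbb E\|F\|_{\mathsf H}^2\le C$, by (6). Step 4 replaces $\mathcal R_\omega(y,y_*)$ by
$$\mathbb E\,\mathcal B_\omega\big(F(\cdot+y),F(\cdot+y_*)\big),$$
where $\mathcal B_\omega$ is the form of Lemma 6 with kernel $b_\omega$. This form does not depend on $\varepsilon$ or $\delta$. Lemma 6 and dominated convergence in $\omega$ give
$$\limsup_{\varepsilon\to0}|E_1-E_2|\le C\sigma^{3/2}+e(\theta,\delta),$$
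where $e$ is bounded and tends to zero as $\delta\to0$.

Integrate in $\theta$ and sum over the $T/\sigma$ slices. The logarithms telescope, so the iterated upper limit in the statement is at most $CT\sigma^{1/2}$. Let $\sigma\to0$. ∎

## 6. Proof of Theorem 1

Take $r\le r_1/2$, which allows $r=ce^{-CT}$. Any time in $[0,T]$ can be made a window endpoint in (9). So, for $g$ and $p$ as in Proposition 7, the measure proportional to $e^{\mu\mathcal A^\delta_{[0,T]}(p)}\mathbb P_{Me^g}$ is dominated at every time. The case $p=0$ proves **(c)**.

### 6.1 Reductions

**The initial law.** Let $\mathcal Z(f)=\int f^Z\chi(Z)\nu(dZ)$, for $f$ bounded by a Gaussian. For $0<a\le1$,
$$\partial_a\log\mathcal Z(af)=\mu\int f(z)\,\mathbb E_{af}\,\chi(Z\cup\{z\})\,dz .$$
The expectation lies between $1-C_f\mu\varepsilon^d$ and $1$. Hence
$$\mu^{-1}\log\mathcal Z(f)\to\int f.\tag{13}$$

If $f^0=\varphi^0e^{-h}$ with $h$ bounded and continuous, then
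$$\frac{d\mathbb P_{f^0}}{d\mathbb P_{\varphi^0}}=e^{-\mu\pi_0(h)}\,\frac{\mathcal Z(\varphi^0)}{\mathcal Z(f^0)} .$$
Near $\varphi$, this factor produces exactly the first term of $\widehat{\mathcal F}$. It therefore suffices to prove (a) under $\mathbb P=\mathbb P_{\varphi^0}$, with rate $I(\varphi)$.

**Uniqueness for (1).** Let $u$ be the difference of two solutions with the same datum. Duhamel's formula and the Gaussian bounds give, for every $R\ge1$,
$$\|u_t\|_{L^1}\le C'\int_0^t\|\langle v\rangle u_s\|_{L^1}ds\le C'R\int_0^t\|u_s\|_{L^1}ds+C''e^{-c'R^2},$$
with constants independent of $R$. Apply Gronwall's lemma and let $R\to\infty$ to get $u=0$.

### 6.2 A compact set of paths

Call a family of events *negligible* if its probabilities are $O(e^{-a\mu})$ for some $a>0$. By item 2 of Lemma 3, there is $C_1$ such that $\{W_J>C_1|J|\mu\}$ is negligible under dominated laws, whenever $0<|J|\le\tau_0$.

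Let $\mathbf X_E$ be the set of càdlàg paths of positive measures with $\sup_t\pi_t(w)\le E$, with the metric $\mathbf d$. Put $E_0=1+\int w\bar M$. Let $\mathcal K\subset\mathbf X_{E_0}$ be the set of continuous paths $\psi$ such that
$$0\le\psi_t\le\bar M,\qquad\int w\,|\psi_{t+s}-S_s\psi_t|\le2C_1s\quad(0\le s\le\tau_0).$$
By Arzelà–Ascoli, $\mathcal K$ is compact. It is also stable under convolution with $K_\delta$.

**Lemma 8.**

1. If $b(t,x,v,v_*)$ is continuous and bounded by a multiple of $\langle v\rangle\langle v_*\rangle$, then $\psi\mapsto\int_0^T\!\int b\,\psi\psi_*$ is continuous on $\mathcal K$.
2. Suppose laws $\mathbb Q_\varepsilon$ of the hard-sphere flow are dominated at every time. If $\mathcal O\supset\mathcal K$ is open in $\mathbf X_{E_0}$, then $\{\pi\notin\mathcal O\}$ is negligible.

*Proof.* For item 1, replace $\psi_{t+s}$ by $S_s\psi_t$ on each slice $[t,t+\sigma]$ of a partition of $[0,T]$. The error is at most $C_{b}T\sigma$, uniformly on $\mathcal K$. Since $\bar M\in\mathsf H$, convergence in $\mathcal K$ implies weak convergence of each $\psi_t$ in $\mathsf H$. So the approximating functionals are continuous by Lemma 6, and so is their uniform limit.

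For item 2, Lemma 3 shows that each of the following countably many events is negligible:

* $\pi_0(w)>E_0$;
* $\pi_t(h)>\int\bar Mh+1/j$, for $j\ge1$, $t/T$ rational, and $h$ in a countable dense family of nonnegative functions in $C_c(\mathbb D)$;
* $W_J>C_1|J|\mu$, for $0<|J|\le\tau_0$ with endpoints that are rational multiples of $T$.

Suppose $\{\pi\notin\mathcal O\}$ is not negligible. Then for each $j$ there is a trajectory $\pi^j\notin\mathcal O$ that avoids the first $j$ of these events.

For $t<t'$ in $J$ we have $\int w\,d|\pi_{t'}-S_{t'-t}\pi_t|\le2W_J/\mu$. Thus the paths $\pi^j$ have weight at most $E_0$ and are asymptotically equicontinuous. A subsequence converges for $\mathbf d$. By lower semicontinuity its limit lies in $\mathcal K\subset\mathcal O$, a contradiction. ∎

A *test pair* $(q,h)$ consists of $q\in C^1$ with $\|q\|\le r_1$, and a continuous $h$ with $|h|\le r$. Put
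$$\mathcal J^\delta_{q,h}(\pi)=\pi_0(h)-\int\varphi^0(e^h-1)+\mathcal A^\delta_{[0,T]}(q).$$
This is continuous on every $\mathbf X_E$, because all its integrands grow at most linearly in each velocity. Proposition 7 applied to $g+h$, together with (13), gives
$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\Big|\frac1\mu\log\mathbb E_{\varphi^0}\,e^{\mu\mathcal J^\delta_{q,h}(\pi)}\Big|=0 .\tag{14}$$

On $\mathcal K$, define $\mathcal J_{q,h}$ in the same way with $\mathcal H$ in place of $\mathcal H^\delta$. There the cutoff is inactive, so $\mathcal H^\delta(\psi_t,q_t)=\mathcal H(K_\delta*\psi_t,q_t)$. By item 1 of Lemma 8 and compactness, $\mathcal J_{q,h}$ is continuous and $\mathcal J^\delta_{q,h}\to\mathcal J_{q,h}$ uniformly on $\mathcal K$. If $\varphi\in\mathcal K$ solves (1), then $\mathcal J_{q,0}(\varphi)$ equals (2).

### 6.3 Concentration under the tilted law

**Lemma 9.** Let $p\in C^1$ with $\|p\|\le r$, and let $\mathbb Q^\delta\propto e^{\mu\mathcal J^\delta_{p,0}}\mathbb P$. Let $\mathcal S$ be the set of solutions of (1) in $\mathcal K$ with datum $\varphi^0$. Suppose that $\mathcal V\supset\mathcal S$ is open and that $\mathcal J_{p,0}<a$ on $\mathcal S$. Then, for all small $\delta$, the complement of
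$$\{\pi\in\mathcal V,\ \mathcal J^\delta_{p,0}(\pi)<a\}$$
is negligible under $\mathbb Q^\delta$.

*Proof.* For $\psi\in\mathcal K$, the derivative of $\mathcal J_{p+\theta q,\,\theta h}(\psi)$ at $\theta=0$ is
$$\int(\psi_0-\varphi^0)h+\psi_T(q_T)-\psi_0(q_0)-\int_0^T\psi_t\big((\partial_t+v\cdot\nabla_x)q\big)dt-\frac12\int_0^T\!\!\int B\psi\psi_*e^{\Delta p}\Delta q .$$
It vanishes for all smooth compactly supported $q,h$ only if $\psi\in\mathcal S$. So each $\psi\in\mathcal K\setminus\mathcal S$ has a test pair with $\mathcal J_{q,h}(\psi)>\mathcal J_{p,0}(\psi)$.

By compactness, there are finitely many test pairs $(q_i,h_i)$ and an $\eta>0$ such that $\mathcal K$ is covered by the sets
$$\mathcal V\cap\{\mathcal J_{p,0}<a-\eta\}\qquad\text{and}\qquad\{\mathcal J_{q_i,h_i}-\mathcal J_{p,0}>2\eta\}.$$
For small $\delta$, uniform convergence then places $\mathcal K$ inside the following open subset of $\mathbf X_{E_0}$:
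$$\mathcal O=\big(\mathcal V\cap\{\mathcal J^\delta_{p,0}<a\}\big)\cup\bigcup_i\big\{\mathcal J^\delta_{q_i,h_i}-\mathcal J^\delta_{p,0}>\eta\big\}.$$
By item 2 of Lemma 8, the complement of $\mathcal O$ is negligible. By Markov's inequality,
$$\mathbb Q^\delta\big(\mathcal J^\delta_{q_i,h_i}-\mathcal J^\delta_{p,0}>\eta\big)\le e^{-\eta\mu}\,\frac{\mathbb E_{\varphi^0}e^{\mu\mathcal J^\delta_{q_i,h_i}}}{\mathbb E_{\varphi^0}e^{\mu\mathcal J^\delta_{p,0}}}.$$
By (14), these events are also negligible for small $\delta$. ∎

### 6.4 Conclusion

**Existence and part (b).** Let $p\in C^1$. If $\mathcal S$ were empty, Lemma 9 with $\mathcal V=\emptyset$ would make the whole space negligible. So by uniqueness $\mathcal S=\{\varphi\}$. For $p=0$ we have $\mathbb Q^\delta=\mathbb P$, and Lemma 9 gives **(b)**.

**Lower bound.** Let $p\in C^1$, let $\mathcal V\ni\varphi$ be open, and let $a>I(\varphi)=\mathcal J_{p,0}(\varphi)$. Then
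$$\mathbb P(\pi\in\mathcal V)\ge e^{-\mu a}\;\mathbb E_{\varphi^0}\big[e^{\mu\mathcal J^\delta_{p,0}}\big]\;\mathbb Q^\delta\big(\pi\in\mathcal V,\ \mathcal J^\delta_{p,0}<a\big).$$
Lemma 9 and (14) give
$$\liminf_{\varepsilon\to0}\frac1\mu\log\mathbb P(\pi\in\mathcal V)\ge-I(\varphi).\tag{15}$$

For Lipschitz $p$, choose $p_j\in C^1$ with $\|p_j\|\le r$ and $p_j\to p$ uniformly. The corresponding solutions $\varphi^j$ lie in $\mathcal K$. By item 1 of Lemma 8, every limit point solves (1) with control $p$. Hence $\varphi$ exists in $\mathcal K$, and by uniqueness $\varphi^j\to\varphi$. The same lemma gives $I(\varphi^j)\to I(\varphi)$. Since $\varphi^j\in\mathcal V$ for large $j$, (15) holds for $\varphi$.

**Upper bound.** Item 1 of Lemma 3 gives $\mathbb P(\pi\notin\mathbf X_E)\le e^{\mu(C-E/8)}$. For $E\ge E_0$ and any test pair $(q,0)$,
$$\mathbb P\big(\mathbf d(\pi,\varphi)\le\alpha\big)\le e^{\mu(C-E/8)}+\mathbb E_{\varphi^0}\big[e^{\mu\mathcal J^\delta_{q,0}}\big]\exp\Big(-\mu\inf_{\psi\in\mathbf X_E,\ \mathbf d(\psi,\varphi)\le\alpha}\mathcal J^\delta_{q,0}(\psi)\Big).$$
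Let $\varepsilon\to0$, then $\alpha\to0$, then $E\to\infty$, and then $\delta\to0$. By (14),
$$\lim_{\alpha\to0}\limsup_{\varepsilon\to0}\frac1\mu\log\mathbb P\big(\mathbf d(\pi,\varphi)\le\alpha\big)\le-\mathcal J_{q,0}(\varphi).$$
Take $q=p_j$. By (2), $\mathcal J_{p_j,0}(\varphi)\to I(\varphi)$. Together with (15), this proves **(a)**. ∎
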